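# Undecidability of Brownian Motion and Non-Computable Walk Dimensions on Self-Similar Sets

Claude

*Autonomous unpublished manuscript*

## Preface

This paper treats two problems of analysis on fractals, for sets built like the Sierpiński carpet or the Menger sponge from an arbitrary pattern of cubes.

1. *Construction of local Dirichlet forms.* We prove that no algorithm decides whether such a set carries a Brownian motion with sub-Gaussian heat kernel estimates. Nor can an algorithm decide whether its stable-like non-local forms have a renormalized limit that is a non-zero regular Dirichlet form.
2. *Determination of the walk dimension.* We prove that the resistance factors greater than one of such sets are exactly the left-computable numbers greater than one. In particular, the walk dimension can be a non-computable number.

Both results hold already for quasiconvex subsets of $\mathbb R^3$.

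## 1 Introduction and Main Results

### 1.1 Motivation and History

Let $K\subseteq\mathbb R^d$ be a self-similar set with Hausdorff dimension $\alpha$ and normalized Hausdorff measure $\nu$. For $\beta>0$, put
$$\mathcal E_\beta(u)=\int_K\int_K\frac{(u(x)-u(y))^2}{|x-y|^{\alpha+\beta}}\,\nu(\mathrm dx)\nu(\mathrm dy),\qquad \mathcal F_\beta=\{u\in L^2(K;\nu):\mathcal E_\beta(u)<\infty\}.$$
Following Yang [Yan19], the *walk dimension* of $K$ is
$$\beta_*=\sup\{\beta>0:(\mathcal E_\beta,\mathcal F_\beta)\text{ is a regular Dirichlet form on }L^2(K;\nu)\}.$$
We say that $K$ *carries a Brownian motion* if some strongly local regular Dirichlet form on $L^2(K;\nu)$ has a heat kernel satisfying, for some $\beta>1$,
$$p_t(x,y)\asymp t^{-\alpha/\beta}\exp\Big(-c\Big(\frac{|x-y|^\beta}{t}\Big)^{\frac1{\beta-1}}\Big),\qquad x,y\in K,\ t\in(0,1).\tag{1.1}$$
The constant $c$ may differ in the two bounds.

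**Construction of local Dirichlet forms.** Brownian motion exists on the Sierpiński gasket [BP88] and on all generalized Sierpiński carpets [BB99]; see also [KZ92] and the recent analytic proof [PI26]. On the gasket and the standard carpet, Grigor'yan and Yang [GY19, Yan19] obtained it from $\Gamma$-limits of non-local forms as $\beta\uparrow\beta_*$. The extension of this method to general fractals is named in [Yan19, Section 1.2] as its ultimate goal.

Some condition is needed, as the examples of Gu and Lau [GL20] and of Cao and Qiu [CQ21] show. For finitely ramified sets the question is finite-dimensional, and Sabot [Sab97] gave a criterion. For infinitely ramified sets there is Kigami's conductive homogeneity [Kig23], but it involves infinitely many scales. One would like a criterion that can be checked on the generating pattern.

**Walk dimension.** For the standard carpet, $\beta_*=\log(8\rho)/\log3$, where $\rho$ is the growth rate of resistances. Barlow [Bar13, Open Problem 2] asked about the determination of this number, and [Yan19] gave bounds. The renormalized resistances are now known to converge [CC24], but $\rho$ remains unknown [CCQ26].

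**Computability.** Undecidable topological properties of self-affine sets were found by Dube [Dub93] and by Jolivet and Kari [JK14]. Our Theorem 1.3 is an analogue of the characterization by Hochman and Meyerovitch [HM10] of the entropies of multidimensional shifts of finite type. The idea of constraining several sequences in all their relative shifts is due to Aanderaa and Lewis [AL74]. Our recursive wiring resembles the recursions defining self-similar groups, for which Bartholdi and Mitrofanov [BM20] proved undecidability results.

### 1.2 Goals of the Paper

We show that no algorithmic criterion of the desired kind exists, and we determine which resistance factors occur. The results concern the Hausdorff measure and the Euclidean metric. They do not give the value of $\rho$ for the standard carpet, and they leave open whether the same phenomena occur in the plane.

### 1.3 Basic Notions

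Let $L\ge3$ and $S\subseteq\{0,\dots,L-1\}^d$, with $N=\#S\ge2$. The elements of $S$ are called *digits*. Put $f_i(x)=(x+i)/L$. The *fractal cube* generated by $(L,S)$ is the non-empty compact set $K=\bigcup_{i\in S}f_i(K)$. Then $\alpha=\log N/\log L$, and $\nu$ is Ahlfors $\alpha$-regular. The *resistance factor* is
$$\rho=L^{\beta_*-\alpha},\qquad\text{so that}\qquad\beta_*=\frac{\log(N\rho)}{\log L}.$$
We call $K$ *quasiconvex* if any $x,y\in K$ are joined by a curve in $K$ of length at most $C|x-y|$.

A real number is *left-computable* if it is the supremum of a computable sequence of rationals, and *right-computable* if it is the infimum of one. It is *computable* if it is both.

### 1.4 Statement of the Main Results

**Theorem 1.1.** *There is an algorithm that assigns to each Turing machine $\mathsf M$ a pair $(L,S)$ generating a quasiconvex fractal cube $K\subseteq\mathbb R^3$ with the following properties.*

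1. *Suppose that $\mathsf M$ halts. Then $\beta_*=\alpha+1$ and $K$ carries a Brownian motion. Every subsequential $\Gamma$-limit of $(\beta_*-\beta)\mathcal E_\beta$ as $\beta\uparrow\beta_*$ is a strongly local regular Dirichlet form satisfying (1.1).*
2. *Suppose that $\mathsf M$ does not halt. Then $\alpha<\beta_*\le\alpha+1/10$ and $K$ carries no Brownian motion. For no $\beta_j\uparrow\beta_*$ and $t_j>0$ does $t_j\mathcal E_{\beta_j}$ $\Gamma$-converge to a non-zero regular Dirichlet form.*

The halting problem is undecidable, so we obtain the following.

**Corollary 1.2.** *For quasiconvex fractal cubes in $\mathbb R^3$, no algorithm decides the existence of a Brownian motion. No algorithm decides the existence of a non-zero regular renormalized $\Gamma$-limit of $\mathcal E_\beta$ as $\beta\uparrow\beta_*$. No algorithm computes $\beta_*$ with error less than $2/5$.*

**Theorem 1.3.** *For a real number $\rho>1$, the following are equivalent.*

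1. *$\rho$ is left-computable.*
2. *$\rho$ is the resistance factor of a fractal cube.*
3. *$\rho$ is the resistance factor of a quasiconvex fractal cube in $\mathbb R^3$.*

For example, $\pi$ is a resistance factor. So is $2+\sum4^{-j}$, summed over the indices $j$ of all halting machines. This gives a single quasiconvex fractal cube whose walk dimension is not computable. The next result shows that such an example cannot carry a Brownian motion.

**Proposition 1.4.** *If a quasiconvex fractal cube carries a Brownian motion and $\rho>1$, then $\rho$ is computable.*

### 1.5 Structure of the Paper

Our fractal contains bundles of curves. Each curve has an address, with one letter for each scale, and it is broken when a finite automaton rejects this address. The conductance of a bundle is governed by the number of surviving addresses.

The main difficulty is that every piece of a curve is again a curve, and must be tested in the same way. Hence no blank memory can be reserved for the computation. We use instead the phases of Sturmian words, on which a new computation can begin at any moment.

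Section 2 expresses $\beta_*$ through discrete capacities. Section 3 constructs the automaton and Section 4 the fractal. Section 5 estimates its capacities, and Section 6 proves the main results.

NOTATION. Constants $c,C$ may vary from line to line, and $\lesssim$, $\asymp$ denote inequalities up to such constants. We write $\|x\|$ for the distance from $x\in\mathbb R$ to $\mathbb Z$, and $|w|$ for the length of a word $w$.

## 2 Preliminary

In this section $K$ is an arbitrary fractal cube. Let $W_n=S^n$. For $w\in W_n$, put
$$f_w=f_{w_1}\circ\dots\circ f_{w_n},\qquad K_w=f_w(K),\qquad Q_w=f_w([0,1]^d).$$
For $v,w\in W_n$, write $v\sim w$ if $Q_v\cap Q_w\ne\emptyset$. A *chain* is a path in this graph, and $B(w,r)$ is a closed ball in it. Put $K_w^*=\bigcup_{v\sim w}K_v$ and
$$D_n(f)=\sum_{v\sim w}(f(v)-f(w))^2,\qquad O_n(u)=\sum_{w\in W_n}\big(\operatorname{osc}_{K_w^*}u\big)^2 .$$

### 2.1 Some Results on Dirichlet Forms

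Every sequence of closed forms on $L^2(K;\nu)$ has a $\Gamma$-convergent subsequence. The limit is a closed form, possibly not densely defined [Dal93]. We also use the following known facts.

**Proposition 2.1.**

1. ([Pie00, GHL03]) *If (1.1) holds, then $(\mathcal E_\gamma,\mathcal F_\gamma)$ is regular for $\gamma<\beta$, and $\mathcal F_\gamma$ contains only constants for $\gamma>\beta$.*
2. ([GHL03, GHL15]) *If $\mathcal E$ satisfies (1.1) with $\beta>\alpha$, then $(\operatorname{osc}_Ku)^2\lesssim\mathcal E(u)$. For each $w\in W_n$ there is a function with values in $[0,1]$, equal to $1$ on $K_w$ and to $0$ outside $K_w^*$, whose energy is at most $CL^{(\beta-\alpha)n}$.*
3. ([Kig12, Theorems 15.10 and 15.11]) *Let $K$ be quasiconvex, and let $(\mathcal E,\mathcal F)$ be a strongly local regular Dirichlet form with $1\in\mathcal F\subseteq C(K)$. If $\sup_u(u(x)-u(y))^2/\mathcal E(u)\asymp|x-y|$, then (1.1) holds with $\beta=\alpha+1$.*

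The next lemma is a variant of the equivalent semi-norms in [Yan19].

**Lemma 2.2.** *For $\beta>\alpha$ we have $\mathcal F_\beta\subseteq C(K)$, and*
$$\mathcal E_\beta(u)\asymp\sum_{n\ge0}L^{(\beta-\alpha)n}O_n(u)\qquad\text{for all }u\in C(K).$$
*The constants are locally uniform in $\beta\in(\alpha,\infty)$.*

*Proof.* A pair $(x,y)$ with $|x-y|<L^{-n}$ lies in $K_w\times K_w^*$ for some $w\in W_n$. Splitting the integral according to $|x-y|$ gives $\lesssim$.

Let $\gamma=(\alpha+\beta)/2$. Telescoping the averages of $u$ over shrinking balls gives, for Lebesgue points with $|x-y|\le r$,
$$(u(x)-u(y))^2\lesssim r^{\gamma-\alpha}\iint_{|x'-x|,\,|y'-x|<3r}\frac{(u(x')-u(y'))^2}{|x'-y'|^{\alpha+\gamma}}\,\nu(\mathrm dx')\nu(\mathrm dy').$$
This proves continuity. It also bounds $O_n(u)$ by $CL^{-(\gamma-\alpha)n}$ times the same integral over $\{|x'-y'|\le CL^{-n}\}$. Multiplying by $L^{(\beta-\alpha)n}$ and summing gives $\gtrsim$. ∎

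### 2.2 Walk Dimension and Discrete Capacities

For $w\in W_k$ and $n\ge1$, let
$$c_n(w)=\min\{D_{k+n}(f):f=1\text{ on }wW_n,\ f=0\text{ on }vW_n\text{ for all }v\not\sim w\}.$$
Let $\phi_{w,n}$ be a minimizer with values in $[0,1]$. Put $c_n=\max_{k,w}c_n(w)$. The number $c_n(w)$ depends only on the pattern of level-$k$ cubes in the block of $5^d$ cubes centered at $Q_w$. There are finitely many patterns, so $(c_n)$ is a computable sequence of rationals.

For $f:W_k\to\mathbb R$, define a function on $W_{k+n}$ by
$$R_nf=\frac{\sum_wf(w)\phi_{w,n}}{\sum_w\phi_{w,n}}.$$
The denominator is at least $1$. On $vW_n$, the values of $R_nf$ are convex combinations of the $f(w)$ with $w\sim v$. If $z\in vW_n$ and $z'\sim z$, then
$$|R_nf(z)-R_nf(z')|\lesssim\big(\operatorname{osc}_{B(v,2)}f\big)\sum_{w\in B(v,2)}|\phi_{w,n}(z)-\phi_{w,n}(z')|.$$
Hence
$$D_{k+n}(R_nf)\le Cc_nD_k(f).\tag{2.1}$$

This yields the usual submultiplicativity (compare [KZ92, Kig23]). Change $\phi_{w,m}$ to $1$ on the neighbors of $wW_m$, and to $0$ on the neighbors of the set where it is required to vanish. This multiplies its energy by at most a constant. Applying $R_n$ to the result gives a competitor for $c_{m+n}(w)$. So $c_{m+n}\le C_0c_mc_n$ for some integer $C_0$, and
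$$\bar\rho:=\lim_{n\to\infty}c_n^{-1/n}=\sup_{n\ge1}(C_0c_n)^{-1/n}.\tag{2.2}$$

**Proposition 2.3.** *For $\beta>\alpha$, the space $\mathcal F_\beta$ is dense in $C(K)$ if and only if $L^{\beta-\alpha}<\bar\rho$. Consequently, $\rho>1$ if and only if $\bar\rho>1$, and in that case $\rho=\bar\rho$.*

*Proof.* Suppose that $\mathcal F_\beta$ is dense. For each $w$, it then contains a function equal to $1$ on $K_w$ and to $0$ on all $K_v$ with $v\not\sim w$. Apply Lemma 2.2 to one such function for each pattern. This gives $\sum_nL^{(\beta-\alpha)n}c_n<\infty$. Since $c_n\ge C_0^{-1}\bar\rho^{-n}$, we get $L^{\beta-\alpha}<\bar\rho$.

Conversely, suppose that $L^{\beta-\alpha}<\bar\rho$. Choose $m$ with $\delta:=Cc_m<L^{-(\beta-\alpha)m}$, where $C$ is the constant in (2.1). Given $g_0:W_k\to\mathbb R$, put $g_{j+1}=R_mg_j$. Then $D_{k+jm}(g_j)\le\delta^jD_k(g_0)$.

For an infinite word with prefixes $w^j\in W_{k+jm}$, the convex hulls of the sets $g_j(B(w^j,2))$ are nested and shrink to a point. Two addresses of the same point of $K$ have adjacent prefixes, so these limits define a function $u$ on $K$. For $w\in W_{k+jm}$ we have
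$$\operatorname{osc}_{K_w^*}u\le\operatorname{osc}_{B(w,3)}g_j.$$
Thus $u$ is continuous and $O_{k+jm}(u)\lesssim\delta^j$. Since $O_{n+1}\le NO_n$, Lemma 2.2 gives $u\in\mathcal F_\beta$.

Taking $k$ large and $g_0=\mathbf 1_{B(w,2)}$, we see that the algebra $\mathcal F_\beta$ separates points. It is therefore dense. Finally, $\mathcal E_\beta$ is always closed and Markovian, so for $\beta>\alpha$ density in $C(K)$ is equivalent to regularity. ∎

### 2.3 The Case $\beta_*=\alpha+1$

**Proposition 2.4.** *Let $K$ be quasiconvex, and suppose that $c_n\lesssim L^{-n}$. Then $\beta_*=\alpha+1$. Every subsequential $\Gamma$-limit $\mathcal E$ of $(\beta_*-\beta)\mathcal E_\beta$ as $\beta\uparrow\beta_*$ is a strongly local regular Dirichlet form satisfying (1.1).*

*Proof.* Let $x\in K_v$ and $y\in K_{v'}$, where $v,v'\in W_n$. By quasiconvexity, $v$ and $v'$ are joined by a chain of at most $C(1+L^n|x-y|)$ cells, all within distance $C(|x-y|+L^{-n})$ of $x$. By the Cauchy–Schwarz inequality,
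$$(f(v)-f(v'))^2\lesssim(1+L^n|x-y|)\,D_n(f),\tag{2.3}$$
and only the terms of $D_n(f)$ along this chain are needed. Hence $c_n\gtrsim L^{-n}$, so $\bar\rho=L$ and $\beta_*=\alpha+1$.

The same chains give $(u(x)-u(y))^2\lesssim|x-y|L^nO_n(u)$ whenever $L^{-n}\le|x-y|$. Multiply by $L^{(\beta-\beta_*)n}$ and sum over these $n$. By Lemma 2.2, uniformly for $\beta$ near $\beta_*$,
$$(u(x)-u(y))^2\lesssim|x-y|^{\beta-\alpha}(\beta_*-\beta)\mathcal E_\beta(u).$$
So an $L^2$-convergent sequence with bounded renormalized energies converges uniformly. The domain of $\mathcal E$ lies in $C(K)$, and $(u(x)-u(y))^2\lesssim|x-y|\,\mathcal E(u)$.

Fix $w\in W_k$ and regard $\phi_{w,n}$ as a step function on $K$. By (2.3) and the Arzelà–Ascoli argument, a subsequence converges uniformly to a continuous function $u$, equal to $1$ on $K_w$ and to $0$ outside $K_w^*$. Summing the local form of (2.3) gives $O_j(u)\lesssim L^{k-j}$ for all $j$. Hence $\mathcal E(u)\lesssim L^k$. It follows that the domain of $\mathcal E$ separates points and that the resistance estimate in Proposition 2.1(3) holds. The Markov property passes to $\Gamma$-limits, so $\mathcal E$ is a regular Dirichlet form.

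Let $u,v$ in the domain have disjoint supports, and take recovery sequences $u_j,v_j$. Replace $u_j$ by $u_j-((-\varepsilon_j)\vee u_j\wedge\varepsilon_j)$, where $\varepsilon_j=\sup|u_j-u|$, and do the same for $v_j$. The new functions are supported in the supports of $u$ and $v$, so $(\beta_*-\beta_j)\mathcal E_{\beta_j}(u_j,v_j)\to0$. Thus $\mathcal E(u\pm v)\le\mathcal E(u)+\mathcal E(v)$, that is, $\mathcal E(u,v)=0$. Since $\mathcal E(1)=0$, the form is strongly local. Proposition 2.1(3) now applies. ∎

## 3 An Automaton Reading Sturmian Words

### 3.1 Background and Statement

Let $\tau=(3-\sqrt5)/2$. For a *phase* $\xi\in[0,1)$, define a binary word by
$$y(\xi)_n=\lfloor\xi+(n+1)\tau\rfloor-\lfloor\xi+n\tau\rfloor,\qquad n\ge0.$$
Deleting its first symbol rotates the phase by $\tau$. The map $\xi\mapsto y(\xi)$ is strictly increasing for the lexicographic order.

Call a word *golden* if each of its finite factors is a prefix of some $y(\xi)$. We use the following standard facts [Lot02, Chapter 2].

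- There are $l+1$ golden words of length $l$. Each occurs with bounded gaps in every infinite golden word.
- An infinite word is golden if and only if, for each $l$, its factors of length $l$ contain $\lfloor l\tau\rfloor$ or $\lceil l\tau\rceil$ ones.
- The substitution $\varphi:0\mapsto01,\ 1\mapsto0$ preserves golden words.

Let $\theta\in[0,1/4]$. A word $x$ over $\{0,\dots,80\}$ is *admissible* if $\|(i-j)\tau\|\le\theta$ whenever $x_i\ne0$ and $x_j\ne0$. Equivalently, the points $i\tau$ with $x_i\neq0$ lie in a closed arc of $\mathbb R/\mathbb Z$ of length $\theta$. If there are any such points, the arc may be taken to start at one of them. By uniform equidistribution, the number $A_l$ of admissible words of length $l$ satisfies
$$\lim_{l\to\infty}A_l^{1/l}=81^\theta.\tag{3.1}$$

An *input* consists of an infinite *data word* over $\{0,\dots,80\}$ and finitely many infinite binary words, called *tracks*. Its first *letter* consists of the first data symbol and the first two symbols of each track. Continuing in this way, we also regard an input as an infinite word of letters.

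An *automaton* has finitely many states, including an initial state $\iota$ and a rejecting state, and finitely many instructions $(p,a)\to(p',J)$. Such an instruction applies in state $p$ when the first letter is $a$. It changes the state to $p'$, and deletes one data symbol, one symbol from each track in $J$, and two symbols from each other track. We say that the tracks move at *speed* one or two. Several instructions may apply, or none. A run *rejects* if it reaches the rejecting state. Runs start in $\iota$ unless stated otherwise.

**Proposition 3.1.** *From a Turing machine $\mathsf M$ and a computable sequence of rationals $(\theta_j)$ with infimum $\theta\in[0,1/4]$, one can compute an automaton with the following properties.*

1. *If $\mathsf M$ does not halt, then no run rejects an input with admissible data and golden tracks.*
2. *Given $l$, the following holds for all large $n$. If an input has no rejecting run of at most $2n$ steps, then the factor of length $l$ at position $n$ is admissible in the data word and golden in each track.*
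3. *If $\mathsf M$ halts, then for all large $n$ every input has a rejecting run of at most $2n$ steps.*

### 3.2 Proof of Proposition 3.1

In state $\iota$, the automaton may remain in $\iota$ with any choice of speeds, or it may begin one of three tests.

**Test 1.** Choose two distinct tracks $y,y'$. Read $y$ at speed one, and compare $y'$ symbol by symbol with either $y$ or $\varphi(y)$. In the second case $y'$ moves at speed one or two, as needed. Reject on finding two successive mismatches of the same kind, both $(0,1)$ or both $(1,0)$.

This test detects factors of equal length whose numbers of ones differ by two. So it never rejects golden tracks.

Conversely, suppose that it rejects from no pair of positions in two bi-infinite tracks. Then the numbers of ones in factors of equal length differ by at most one between $y$ and $y'$, and also between $\varphi(y)$ and $y'$. So the three words have a common frequency $t$ of ones. The equation $t=(1-t)/(2-t)$ gives $t=\tau$.

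Among the factors of $y'$ of length $l$, one has at most $\lfloor l\tau\rfloor$ ones and another has at least $\lceil l\tau\rceil$ ones. Hence every factor of $y$ of length $l$ has $\lfloor l\tau\rfloor$ or $\lceil l\tau\rceil$ ones. Thus $y$ is golden.

**Counters.** We analyze the other tests only on golden tracks. A finite run reads finite prefixes, so we may assume that each track equals some $y(\xi)$.

By moving all tracks at speed one and recording first mismatches, the automaton learns the order in $[0,1)$ that given phases had when the comparison began. If two of these phases coincide, the comparison never ends. In particular, the automaton can learn the cyclic order of distinct phases, which a common rotation does not change.

Reserve two reference tracks, and view all phases in the frame rotating with them. The reference phases bound an oriented arc $I$. One step can move any other phase by $+\tau$, using speed two on its track alone. One step can also move it by $-\tau$, using speed two on all the remaining tracks.

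Represent a counter with value $m\ge0$ by a track with phase $\xi+m\tau$. At the start, check that $\xi\in I$. After each increment, check that the phase is outside $I$. If a check fails, the run stops without rejecting.

As long as the run continues, a counter is zero exactly when its phase is in $I$. So every run simulates a counter machine correctly. Conversely, any finite computation is simulated to its end if $I$ is short enough and the counters start at generic points of $I$. Counter machines can carry out any algorithm [Min67].

**Test 2.** Simulate $\mathsf M$, and reject if it halts.

**Test 3.** Use four more tracks, with phases $\zeta_1,\dots,\zeta_4$. Moving all tracks at speed one, choose two times $i<j$ at which the data symbol is non-zero. By comparisons begun at these times, check that in $[0,1)$
$$\zeta_1<\zeta_2<\zeta_3<\zeta_4\ \text{ at time }i,\qquad \zeta_3<\zeta_4<\zeta_1<\zeta_2\ \text{ at time }j.$$
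In the rotating frame, the origin of the circle has moved by $-(j-i)\tau$. Its two positions are separated on one side by the arc $(\zeta_1,\zeta_2)$ and on the other by $(\zeta_3,\zeta_4)$.

For each of these two arcs, use the counters to search for $m,m',l$ with two properties. First, $\|(m-m')\tau\|>\theta_l$. Second, the phase of the first counter lies in the arc when this counter holds $m$, and also when it holds $m'$. Reject when both searches succeed.

If this test rejects, both arcs are longer than $\theta$. Then $\|(j-i)\tau\|>\theta$, so the data word is not admissible.

Conversely, suppose that $x_i,x_j\ne0$ and $\|(j-i)\tau\|>\theta$. Choose the $\zeta$'s close to the two positions of the origin, and choose a generic phase for the first counter. Both searches then succeed, because the multiples of $\tau$ are dense. Choosing $I$ short enough, we obtain golden tracks on which the test rejects.

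**Conclusion.** Part (1) follows from the analysis of the three tests.

For (2) and (3), take inputs with no rejecting run of at most $2n$ steps, along a sequence $n\to\infty$. Shift the data word and every track by $n$ symbols, and pass to a bi-infinite limit.

The loops in $\iota$ can create any fixed non-negative offsets of the tracks relative to the data word. So no test rejects the limit from any starting positions in which no track is behind the data word. By Test 1, all tracks of the limit are golden.

Every finite golden word occurs arbitrarily far to the right in each track. So Tests 2 and 3 can be started on any prescribed golden prefixes. Therefore $\mathsf M$ does not halt, and the data word of the limit is admissible. A sequence of counterexamples to (2) or (3) would contradict these conclusions. ∎

## 4 Construction of the Fractal Cube

### 4.1 Background and Statement

Sections 4 and 5 prove the following theorem.

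**Theorem 4.1.** *Let $\mathsf M$ and $(\theta_j)$ be as in Proposition 3.1, and let $\lambda\ge3$ be an odd integer. From these one can compute $L>\max\{\lambda,3^{10}\}$ and $S\subseteq\{0,\dots,L-1\}^3$ such that $K$ is quasiconvex and the following hold.*

1. *The functions $u\in C(K)$ with $\sup_nL^nO_n(u)<\infty$ are dense in $L^2(K;\nu)$.*
2. *If $\mathsf M$ halts, then $c_n\lesssim L^{-n}$.*
3. *If $\mathsf M$ does not halt, then $\bar\rho=\lambda\cdot81^{-\theta}$.*

### 4.2 Hubs and Arrows

Take the automaton of Proposition 3.1. The *commands* are the idle command $0$, the states, and the symbols $[i,b]$, which mean "prefix the symbol $b$ to track $i$". Choose an odd $q\ge7$ and identify the non-idle commands with distinct integers in $[2,q-2]$.

A *hub* is a pair $(a,r)$, where $a$ is a letter and $r\in\mathbb Z/q\mathbb Z$ is called its *register*. We join hubs by *arrows*. Each arrow has a direction in $\{\mathbf e_1,\mathbf e_2,\mathbf e_3\}$ and a *label*, which is a word in the commands and their formal inverses. Write $b_1^ib_2^i$ for the two symbols of $a$ on track $i$.

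| Direction | Arrow | Label |
|---|---|---|
| $\mathbf e_1$ | $(a,0)\to(a,0)$ | $\iota$ |
| $\mathbf e_2$ | $(a,r)\to(a,r+1)$, for every $r$ | $\iota$ |
| $\mathbf e_3$ | $(a,0)\to(a,0)$ | $\iota$ |
| $\mathbf e_3$ | $(a,[i,b])\to(a',[i,b])$ | $\iota\,[i,b_2^i]$ |
| $\mathbf e_3$ | $(a,p)\to(a,p)$, for every non-rejecting state $p$ | $\iota\prod g_J\,p'\,g_J^{-1}$ |

Here $a'$ is $a$ with $b_1^ib_2^i$ replaced by $b\,b_1^i$. The product runs over all instructions $(p,a)\to(p',J)$, in any fixed order, and $g_J=\prod_{i\in J}[i,b_2^i]$.

Arrows preserve the data symbol. Each hub is the source of at most one arrow in each direction, and it meets at most six ends of arrows.

### 4.3 The Digit Set

An *edge* joins two points of $\mathbb Z^3$ at Euclidean distance one. We write $e^-,e^+$ for its ends, so that $e^+-e^-\in\{\mathbf e_1,\mathbf e_2,\mathbf e_3\}$. The *residue* $\operatorname{res}(v)$ of $v\in\mathbb Z^3$ is its second coordinate modulo $q$.

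The *command* of an edge $e$ parallel to $\mathbf e_3$ is $\operatorname{res}(e^-)$. Other edges have command $0$. A path *reads* $r$ when it goes up an edge with command $r\ne0$, and reads $r^{-1}$ when it goes down such an edge. We call $q\mathbb Z^3$ the *coarse grid*.

**Step 1: one box.** Choose a rational point in the open unit cube for each hub. For each arrow with direction $\mathbf e$, choose a rational *entrance* on the face with outer normal $-\mathbf e$. Its translate by $\mathbf e$ is the *exit*. Take all transversal coordinates of all entrances distinct and in $(0,1)$.

Join the source hub to the exit, and the entrance to the target hub, by simple polygonal arcs through the open cube. We require rational vertices and sides parallel to the axes, and that the arcs meet only at common hubs. This is possible because at most six arcs end at a hub, and finitely many segments do not disconnect an open cube.

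By adding detours and thin zigzags, arrange two further properties. The first arc of each arrow has a side parallel to $\mathbf e_1$ and a side directed along $+\mathbf e_2$. The total length of the two arcs is the same for all arrows.

Pad the labels with zeros to a common length divisible by $q$. Dilate the picture by a large integer $R$, so that all its vertices lie in $2q\mathbb Z^3$. On the $+\mathbf e_2$ side of each first arc, choose pairwise disjoint interior coarse edges, one for each symbol of the label, in order. Replace the coarse edge for the symbol $r$, respectively $r^{-1}$, by the path with steps
$$\mathbf e_3^{3}\,\mathbf e_2^{r}\,\mathbf e_3\,\mathbf e_2^{q-r}\,\mathbf e_3^{-4},\qquad\text{respectively}\qquad\mathbf e_3^{4}\,\mathbf e_2^{r}\,\mathbf e_3^{-1}\,\mathbf e_2^{q-r}\,\mathbf e_3^{-3}.$$
Each replacement adds eight steps, and the first arc now reads the label. The two arcs have total length $R+\ell_0$, where $\ell_0$ is a multiple of $2q$.

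**Step 2: many copies.** Let $t$ be a large odd multiple of $q$, and put
$$\kappa=t^2,\qquad\ell=\lambda\kappa,\qquad L=\ell-\ell_0.$$
Then $L$ is an odd multiple of $q$. Let $U$ be a multiple of $q$ nearest to $L/20$, and put $z_0=(7U,5U,3U)$. Take $t$ so large that $L>\max\{\lambda,3^{10}\}$ and $4Rt<U/2$.

Place $\kappa$ copies of the box at $z_0+2R(i,j,i+j)$, for $0\le i,j<t$. They lie in $\Omega=z_0+[0,4Rt]^3$, and no line parallel to an axis meets two of them. Repeat this configuration with period $L$ in each direction.

For each copy of an arrow with direction $\mathbf e$, join its exit by a straight segment to its entrance in the box translated by $L\mathbf e$. These segments are disjoint, by the choice of the transversal coordinates. We call the resulting path from hub to hub a *lane*.

Let $S_0$ be the set of lattice points of lanes in $\{0,\dots,L-1\}^3$. By construction, the following hold.

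**(S1)** The subgraph of $\mathbb Z^3$ induced on $S_0+L\mathbb Z^3$ is the union of the lanes. Lanes are simple paths with $\ell$ edges, and they meet only at hubs.

**(S2)** Hubs have residue zero. Each lane contains an edge parallel to $\mathbf e_1$, and all such edges have residue zero. Exactly one edge of each lane, its *gate*, passes from one period cube to the next, and its command is $0$. The part of the lane before the gate reads the label. All edges after the gate have command $0$.

**Step 3: connecting digits.** Let $S$ consist of $S_0$ together with the lattice points of

- the four main diagonals of $\{0,\dots,L-1\}^3$;
- the four diagonals of each coarse cube in $\Omega$;
- the segments from $(4U,4U,4U)$ to $(6U,6U,2U)$, and from there to $z_0$.

**(S3)** No digit of $S_0$ is a lattice neighbor of a digit of $S\setminus S_0$. Apart from the eight *corner digits*, each digit with a coordinate equal to $0$ or $L-1$ belongs to $S_0$ and has its other two coordinates in $[L/10,L/2]$.

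Indeed, each point of $S_0$ has two coordinates close to two different members of $\{3U,5U,7U\}$. So it is far from the main diagonals. A coarse vertex outside $S_0$ has no neighbor in $S_0$.

Consider any other point on a diagonal of a coarse cube. If a neighbor of it has a coordinate congruent to $0$ modulo $q$, then the other two coordinates of that neighbor are congruent to $\pm1$. A point of $S_0$ either has two coordinates congruent to $0$, or has first coordinate congruent to $0$ and third congruent to $3$ or $4$. This proves (S3).

The diagonals in $\Omega$ pass through all hubs. Hence the cubes off the main diagonals form a connected set. This set touches the cubes on the main diagonals only at one corner of the cube with digit $(4U,4U,4U)$. Since $L$ is odd, we obtain the last property.

**(S4)** Fix a main diagonal. Each component of the union of the other level-one cubes meets the $L$ cubes of this diagonal in exactly one point. That point belongs neither to the first two nor to the last two of these cubes.

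### 4.4 Good Functions

The set $K$ contains the four diagonals of the unit cube. Two touching cubes of the same level share a corner, and $W_1$ is connected by (S4). So the center of each level-one cell is joined to the center of $K$ by a curve in $K$ of bounded length. By iteration, the same holds for every point of $K$. Points at distance less than $L^{-n}$ lie in touching level-$n$ cells, so $K$ is quasiconvex.

Let $z,\bar z$ be opposite corners of the unit cube, and let $i_0,\dots,i_{L-1}$ be the digits on the diagonal from $z$ to $\bar z$. Consider continuous functions $u:K\to[0,1]$ with $u(z)=0$ and $u(\bar z)=1$. Define
$$Tu=(j+u\circ f_{i_j}^{-1})/L\quad\text{on }K_{i_j},$$
and extend $Tu$ continuously by a constant on each component in (S4).

The map $T$ is a contraction in the uniform norm. Let $\psi_z$ be its fixed point. It takes the values $0$ and $1$ only at $z$ and $\bar z$. Its oscillation is $L^{-n}$ on the $L^n$ level-$n$ cells along the diagonal, and zero on all others. Hence
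$$O_n(\psi_z)\lesssim L^{-n}.\tag{4.1}$$

*Proof of Theorem 4.1(1).* Let $w$ be a word whose last digit is $(1,1,1)$. The cell $K_w$ meets the other cells of its level only at two opposite corners. So the functions $\min\{1,j\psi_0(1-\psi_0)\}\circ f_w^{-1}$, extended by zero, are continuous. Each satisfies $\sup_nL^nO_n<\infty$, and they converge to $\mathbf 1_{K_w}$ in $L^2$ as $j\to\infty$. Up to null sets, every cell is a countable disjoint union of such cells. ∎

We need one more family of functions. Let $\Phi$ equal $1$ on $[0,1/L]$ and $0$ on $[2/L,1]$, and be linear in between. Given a corner $x$ of a level-$j$ cell, define
$$\chi_{j,x}=\Phi\circ\psi_z\circ f_w^{-1}\quad\text{on each }K_w\text{ with }w\in W_j\text{ and }f_w(z)=x,$$
and put $\chi_{j,x}=0$ elsewhere. By (S3) and (S4), this function is continuous. It equals $1$ on the level-$(j+1)$ cells containing $x$, and it vanishes at maximum-norm distance at least $2L^{-j-1}$ from $x$. By (4.1),
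$$O_n(\chi_{j,x})\lesssim L^{j-n}.\tag{4.2}$$

## 5 Resistance Estimates

Given $\Lambda_0\subseteq\mathbb Z^3$, put $\Lambda_{m+1}=L\Lambda_m+S_0$. We regard these sets as induced subgraphs of $\mathbb Z^3$. A vertex $v\in\Lambda_m$ has *ancestors* $v^j\in\Lambda_j$ and digits $v_j=v^j-Lv^{j-1}\in S_0$.

Each digit of $S_0$ belongs to one of the $\kappa$ copies and carries one data symbol. So $v$ has a *copy word* and a *data word* of length $m$. Both are constant along walks in $\Lambda_m$.

We identify $w\in W_n$ with the lattice point $\sum_jw_jL^{n-j}$.

### 5.1 Lower Bound

**Lemma 5.1.** *If $\mathsf M$ does not halt, then $c_m\ge A_m\kappa^m/(2\ell^m)$.*

*Proof.* Let $\mathcal I$ be the set of inputs with admissible data and golden tracks. Let $e$ be an edge of a lane. Call a pair $w^-,w^+\in\mathcal I$ *legal* for $e$ in each of the following cases.

- The command of $e$ is $0$, and $w^+=w^-$.
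- The command is $[i,b]$, and $w^+$ is $w^-$ with $b$ prefixed to track $i$.
- The command is a state $p$, $w^+=w^-$, and no run starting from $p$ rejects $w^-$.

Fix a copy word. For $v\in\mathbb Z^3$ and $w\in\mathcal I$ with letters $w_1,w_2,\dots$, let $v*w$ be the vertex with ancestor $v^0=v$ whose digits are the hubs
$$(w_1,\operatorname{res}(v)),\ (w_2,0),\ \dots,\ (w_m,0),$$
taken in the prescribed copies. We claim that, for a legal pair and $\Lambda_0=\{e^-,e^+\}$, a walk of $\ell^m$ steps in $\Lambda_m$ joins $e^-*w^-$ to $e^+*w^+$.

This is trivial for $m=0$. For the inductive step, the table provides an arrow in the direction of $e$ from $(w_1^-,\operatorname{res}(e^-))$ to $(w_1^+,\operatorname{res}(e^+))$. Attach the input $w_2^-w_3^-\cdots$ to the first vertex of its lane. Carry it along the lane, prefixing $b$ to track $i$ on reading $[i,b]$ and removing it on reading $[i,b]^{-1}$. At the last vertex the input is $w_2^+w_3^+\cdots$.

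Each prefixed symbol is the one that preceded the remaining track in $w^-$. So all the attached inputs lie in $\mathcal I$. The pair at each edge of the lane is legal. For the initial command $\iota$ this is Proposition 3.1(1). For a command $p'$, a rejecting run from $p'$ would extend to one from $p$. Concatenating the $\ell$ walks given by induction proves the claim.

Choose digits $v,\ v+\mathbf e_1,\ v+2\mathbf e_1$ on a lane. For each admissible data word and each copy word of length $m$, the claim gives a chain of $2\ell^m$ steps from $vW_m$ to $(v+2\mathbf e_1)W_m$. These chains are pairwise disjoint. Each contributes at least $(2\ell^m)^{-1}$ to the energy of $\phi_{v,m}$. ∎

### 5.2 Crossings

For the upper bound we must control all walks, including those that go back and forth.

Regard $\Lambda_j$ as a metric graph. Over each of its edges $e$ lie the lanes with the direction of $e$, running from $Le^-+S_0$ to $Le^++S_0$. The rest of $\Lambda_{j+1}$ consists of hubs and of parts of lanes pointing toward missing neighbors.

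Define a continuous map $P:\Lambda_{j+1}\to\Lambda_j$ as follows. It maps each lane over $e$ linearly onto $e$. It maps the hubs and the incomplete lanes in $Lv+S_0$ to $v$.

Let $\gamma$ be a continuously parametrized walk in $\Lambda_m$, and let $e$ be an edge of $\Lambda_j$. We say that $\gamma$ *crosses* $e$ during a time interval $T$ if $P^{m-j}\gamma$ goes from one end of $e$ to the other, staying in the interior of $e$ in between.

By induction on $m-j$, the vertices visited during $T$ have $j$-th ancestors in $\{e^-,e^+\}$. At the ends of $T$, the $j$-th ancestor equals $P^{m-j}\gamma$. The preimage under $P$ of an open edge is a disjoint union of open lanes. Therefore:

> **(C)** If $j<m$ and $\gamma$ crosses $e$ during $T$, then $P^{m-j-1}\gamma$ runs through a single lane over $e$, from hub to hub. In particular, $\gamma$ crosses each of the $\ell$ edges of this lane during a subinterval of $T$.

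A *flag* is a sequence of edges $e_j$ of $\Lambda_j$, $0\le j\le m$, obtained by repeated use of (C). Thus one walk crosses them during nested intervals $T_0\supseteq\dots\supseteq T_m$. A walk that crosses $e_0$ gives $\ell^m$ flags with distinct last edges.

Let $F_m$ be the largest possible number of flags starting with $e_0$, counting all walks together. The maximum is over all $\Lambda_0$, and all edges $e_0$ of $\Lambda_0$ that are parallel to $\mathbf e_1$ and have residue zero.

**Proposition 5.2.** *We have $\limsup_mF_m^{1/m}\le81^\theta\kappa\ell$. If $\mathsf M$ halts, then $F_m=0$ for all large $m$.*

*Proof.* Fix such a flag, and restrict its walk $\gamma$ to $T_0$.

*Step 1: the registers are determined.* Each digit of $S_0$ is a hub or is joined to a hub by a part of a lane within its own period cube. Give it the register of that hub. For $j<m$, the quantity
$$(\text{register of }v_{j+1})-\operatorname{res}(v^j)$$
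is constant along $\gamma$. Indeed, its two terms change only when $v^j$ moves parallel to $\mathbf e_2$, and then they change by the same amount.

By (C) and (S2), the walk crosses an edge of $\Lambda_j$ that is parallel to $\mathbf e_1$ and has residue zero. All lanes over this edge have register zero. Therefore, along $\gamma$,
$$\text{the register of }v_{j+1}\text{ equals }\operatorname{res}(v^j).\tag{5.1}$$

*Step 2: the tracks are preserved.* Fix a track $i$. We assign a word $o(s)$ of length one or two to each digit $s\in S_0$.

If $s$ is a hub with letter $a$, or lies after the gate on a lane ending at such a hub, put $o(s)=b_1^ib_2^i$. Suppose instead that $s$ lies before the gate on a lane starting at such a hub. Put $o(s)=b_1^i$ if the lane has read $[i,b_2^i]$ once more than its inverse before reaching $s$. Otherwise put $o(s)=b_1^ib_2^i$.

The table shows that $o$ changes along an edge $e$ of a lane in only two cases:

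- if $e$ has command $[i,b]$, then $o(e^-)=o(e^+)\,b$;
- if $e$ is the gate of a lane with direction $\mathbf e_3$ and register $[i,b]$, then $o(e^+)=b\,o(e^-)$.

For a vertex $v\in\Lambda_j$, put $H(v)=o(v_1)\cdots o(v_j)$.

Consider one step of $\gamma$, and let $j$ be the least index at which the ancestor changes. All digits after the $j$-th pass through gates. If $j=0$, the step is parallel to $\mathbf e_1$ and $H$ does not change.

Let $j\geq1$. Gates have command $0$, so (5.1) shows that $o(v_l)$ does not change for $l>j+1$. Again by (5.1), $o(v_j)$ and $o(v_{j+1})$ change only if the edge traveled by $v^j$ has a command $[i,b]$. In that case the symbol $b$ passes between the end of $o(v_j)$ and the beginning of $o(v_{j+1})$.

Thus $H$ is unchanged unless $j=m$. In that case either $H$ is unchanged or $H(e^+)$ is $H(e^-)$ without its last symbol. The same argument applies to the walk of the ancestors at each depth. In particular:

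> **(H)** During any time interval in which $|H(\gamma)|\ge n$, the first $n$ symbols of $H(\gamma)$ are constant.

Let $y=H(e_m^-)$. Let $h_j\in\Lambda_j$ be the source hub of the lane containing $e_j$, and put
$$n_j=|H(h_j)|=|H(e_{j-1}^-)|+2.$$
The value of $H$ is constant from the gate to the end of this lane. So $|H(e_j^-)|\in\{n_j-1,n_j\}$, and hence $n_{j+1}-n_j\in\{1,2\}$.

During $T_{j-1}$, the first $j-1$ digits contribute at least $n_j-3$ symbols to $H(\gamma)$. Each other digit contributes at least one. By (H),
$$H(\gamma)\text{ and }y\text{ have the same first }n_j+m-j-2\text{ symbols during }T_{j-1}.\tag{5.2}$$
At one end of $T_{j-1}$ the $j$-th ancestor is $h_j$. So $H(h_j)$ is a prefix of $y$ for $j\le m-2$. All of this holds for every track, with $y$ and $n_j$ depending on the track.

*Step 3: the automaton does not reject.* Let $x_1\cdots x_m$ be the data word, and fix $j\ge1$. Form an input from $x_{j+1}\cdots x_m$ and the words $y$ with their first $n_j$ symbols deleted, extending all of them arbitrarily. We claim that this input has no rejecting run of $n$ steps with $2n+4\le m-j$.

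Given such a run, we construct edges $e'_s$ of $\Lambda_{j+s}$, for $0\le s\le n$, crossed during nested subintervals of $T_{j-1}$. They will have two properties:

- the command of $e'_s$ is the state of the run after $s$ steps;
- on each track, $|H((e'_s)^-)|-n_j$ is the number of symbols deleted in these $s$ steps.

Let $e'_0$ be the edge reading the initial $\iota$ on the lane of $e_j$. Given $e'_s$, property (C) provides a lane over it. By (5.1), the register of this lane is the current state.

For each track, the word $H$ at the source hub of this lane has length at most $n_j+2s+2$. By (5.2), it is a prefix of $y$. So the letter of this hub is the letter that the automaton now sees.

If $s<n$, the label of the lane therefore contains the word $g_Jp'g_J^{-1}$ of the next instruction in the run. Let $e'_{s+1}$ be the edge reading this $p'$. On this edge, $o$ has length one for the tracks in $J$ and length two for the others, as required.

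For $s=n$, we obtain a lane with direction $\mathbf e_3$ whose register is the rejecting state. No such lane exists, and the claim follows.

If $\mathsf M$ halts, Proposition 3.1(3) now gives $F_m=0$ for large $m$.

*Step 4: counting.* Fix $l$. Apply Step 3 for each $j$, together with Proposition 3.1(2) for length $l+1$. Since $n_{j+1}-n_j\le2$, every factor of length $l$ is admissible in the data word and golden in each $y$. The only exceptions lie within a distance of the ends that depends on $l$ but not on $m$.

So there are at most $C_lA_l^{m/l}$ possible data words. For each track, there are at most $C_l\,m(l+1)^{2m/l}$ possible words $y$.

Suppose that we know these words, the copy word, and the position of each $e_j$ along its lane. If $j\le m-2$, then $e_{j-1}$ determines $h_j$: its register is given by (5.1), and its letter is read from $x_j$ and the words $y$. Only one lane leaves $h_j$ in the direction of $e_{j-1}$, so $e_j$ is determined. There are boundedly many choices for the last two edges. Hence
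$$\limsup_{m\to\infty}F_m^{1/m}\le\kappa\ell\,A_l^{1/l}(l+1)^{C/l},$$
where $C$ is twice the number of tracks. Let $l\to\infty$ and use (3.1). ∎

### 5.3 Upper Bound

**Lemma 5.3.** *For $m\ge1$ and $n\ge m+3$,*
$$c_n\le C\ell^{-2m}F_m\,c_{n-m-2}+C_mL^{-n}.\tag{5.3}$$
*Here $C$ is independent of $m$ and $n$, and $C_m$ is independent of $n$.*

*Proof.* Fix $w\in W_k$, and say that words of length $k+j$ have *depth* $j$. Consider chains in $W_{k+n}$ that start in $wW_n$ and stop on first entering some $vW_n$ with $v\not\sim w$. They stay in the block of $5^3$ level-$k$ cubes centered at $Q_w$.

We shall assign lengths $\sigma(z,z')\ge0$ to adjacent pairs so that each such chain has length at least one. Then $(1-\operatorname{dist}_\sigma(\cdot,wW_n))^+$ is a competitor for $c_n(w)$, and so $c_n(w)\le\sum\sigma^2$.

*Case 1: some word in the chain has a corner digit at a depth $j\in[1,m+3]$.* One of the functions $\chi_{k+j-1,x}$ equals $1$ on its cell and vanishes on an end cell of the chain. Put
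$$\sigma_1(z,z')=\sum_\chi|\chi(z)-\chi(z')|.$$
The sum runs over the at most $C_m$ functions of this kind in the block, evaluated at the centers of cells. The chain has $\sigma_1$-length at least one. By (4.2), $\sum\sigma_1^2\le C_mL^{-n}$.

*Case 2: there is no such digit.* Let $j\le m+2$. Successive ancestors of depth $j$ are then equal or lattice neighbors. Otherwise the digits of depth $j+1$ would have two coordinates in $\{0,L-1\}$, and would be corner digits by (S3).

Let $1\le j\le m+2$. At a step where the ancestor of depth $j-1$ changes, the digits of depth $j$ lie in $S_0$, by (S3). By (S3) again, they lie in $S_0$ along the whole chain. So the ancestors of depth $m+2$ form a walk in $\Lambda_{m+2}$, where $\Lambda_0=\mathbb Z^3$.

The projection of this walk to $\Lambda_1$ has displacement at least $L-1$, so the walk crosses an edge of $\Lambda_1$. By (C) and (S2), it crosses an edge $e_0$ of $\Lambda_2$ that is parallel to $\mathbf e_1$ and has residue zero. There are at most $C$ possibilities for $e_0$ in the block.

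Consider all flags $e_0,\dots,e_m$ starting with these edges, with $\Lambda_2$ in the role of $\Lambda_0$. Let $V\subseteq W_{k+m+2}$ be the set of words that occur as $e_m^-$. Then $\#V\le CF_m$, and the chain meets $vW_{n-m-2}$ for at least $\ell^m/3$ words $v\in V$.

For each such $v$, the function $\phi_{v,n-m-2}$ takes both values $0$ and $1$ on the chain. So the chain has length at least one for
$$\sigma_2(z,z')=3\ell^{-m}\sum_{v\in V}|\phi_{v,n-m-2}(z)-\phi_{v,n-m-2}(z')|.$$
Only boundedly many terms are non-zero for a given pair. Hence $\sum\sigma_2^2\le C\ell^{-2m}F_mc_{n-m-2}$.

Taking $\sigma=\max\{\sigma_1,\sigma_2\}$ proves (5.3). ∎

*Proof of Theorem 4.1(2) and (3).* If $\mathsf M$ halts, choose $m$ with $F_m=0$. Then (5.3) gives $c_n\lesssim L^{-n}$.

Suppose that $\mathsf M$ does not halt. Iterating (5.3) gives, for every $m$,
$$\bar\rho^{-1}\le\max\big\{L^{-1},\ (C\ell^{-2m}F_m)^{1/(m+2)}\big\}.$$
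Let $m\to\infty$. Since $\kappa/\ell=1/\lambda>1/L$, Proposition 5.2 gives $\bar\rho^{-1}\le81^\theta/\lambda$. Lemma 5.1 and (3.1) give the opposite inequality. ∎

## 6 Proofs of the Main Results

### 6.1 Proof of Theorem 1.1

Apply Theorem 4.1 with $\theta=0$ and $\lambda=3$. If $\mathsf M$ halts, Proposition 2.4 gives all the assertions.

Suppose that $\mathsf M$ does not halt. By Proposition 2.3,
$$\beta_*=\alpha+\frac{\log3}{\log L}\le\alpha+\frac1{10}.$$
By Theorem 4.1(1) and Lemma 2.2, $\mathcal F_\gamma$ is dense in $L^2(K;\nu)$ for all $\gamma\in(\alpha,\alpha+1)$.

If (1.1) held, Proposition 2.1(1) would give $\beta=\beta_*$, and $\mathcal F_\gamma$ would be trivial for all $\gamma>\beta_*$. So $K$ carries no Brownian motion.

Let $\mathcal E$ be the $\Gamma$-limit of $t_j\mathcal E_{\beta_j}$, where $\beta_j\uparrow\beta_*$. Note that $\mathcal E_\beta\le C\mathcal E_{\beta'}$ uniformly for $\beta\le\beta'\le\beta_*$.

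If $\liminf t_j=0$, then $\mathcal E$ vanishes on $\mathcal F_{\beta_*}$, which is dense in $L^2$. By lower semicontinuity, $\mathcal E=0$.

If $\liminf t_j>0$, the lower semicontinuity of $\mathcal E_\beta$ gives $\mathcal E\ge c\,\mathcal E_\beta$ for all $\beta<\beta_*$, with $c$ independent of $\beta$. By Fatou's lemma, the domain of $\mathcal E$ lies in $\mathcal F_{\beta_*}$. By Proposition 2.3, this space is not dense in $C(K)$. So $\mathcal E$ is not regular. ∎

### 6.2 Proof of Theorem 1.3

Clearly (3) implies (2). By Proposition 2.3 and (2.2), a resistance factor greater than one is the supremum of a computable sequence. So (2) implies (1).

Let $\rho>1$ be left-computable. Choose a power $\lambda$ of $3$ with $\rho\le\lambda<3\rho$, and define $\theta\in[0,1/4)$ by $81^\theta=\lambda/\rho$. Then $\theta$ is right-computable. Apply Theorem 4.1 with a machine that does not halt. The resulting quasiconvex fractal cube has $\bar\rho=\rho$, so its resistance factor is $\rho$ by Proposition 2.3. ∎

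### 6.3 Proof of Proposition 1.4

Let $r_n$ be the least constant such that $(\operatorname{osc}f)^2\le r_nD_n(f)$ for all $f:W_n\to\mathbb R$. This is a computable sequence of rationals, bounded away from zero.

Let $f:W_{n+m}\to\mathbb R$. Choose any $z_w\in wW_m$ for each $w\in W_n$, and put $g(w)=f(z_w)$. If $K_v\cap K_w\ne\emptyset$, then $(g(v)-g(w))^2$ is at most $Cr_m$ times the energy of $f$ on $vW_m\cup wW_m$.

By quasiconvexity, any $v\sim w$ are joined by boundedly many successively intersecting cells. So $D_n(g)\lesssim r_mD_{n+m}(f)$. Since the $z_w$ are arbitrary, $r_{n+m}\le C_1r_nr_m$ for some integer $C_1$. Thus
$$\lim_{n\to\infty}r_n^{1/n}=\inf_{n\ge1}(C_1r_n)^{1/n}$$
is right-computable. Testing with $\phi_{w,n}$ for a fixed small cell shows that this limit is at least $\bar\rho=\rho$.

Let $\mathcal E$ satisfy (1.1), so that $\beta=\beta_*$. Normalize the level-$n$ functions of Proposition 2.1(2) to a partition of unity, and use it to interpolate a function $f:W_n\to\mathbb R$. The resulting function $u$ satisfies
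$$\mathcal E(u)\lesssim\rho^nD_n(f),\qquad |u-f(w)|\le D_n(f)^{1/2}\ \text{ on }K_w.$$
Since $(\operatorname{osc}u)^2\lesssim\mathcal E(u)$, we get $r_n\lesssim\rho^n$. Therefore $\rho=\lim r_n^{1/n}$ is right-computable. It is left-computable by Theorem 1.3. ∎
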